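\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\claim}[2]{\medskip\noindent{\bf Claim~#1.} {\sl #2}\par\medskip\noindent{\em Proof of Claim~#1.} }

\title{Connectivity for Cycles through Independent Edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a set of $k$ independent edges in a $k$-connected graph $G$. Lov\'asz and Woodall conjectured in the 1970s that some cycle of $G$ contains $L$, provided that $k$ is even or $G-L$ is connected. H\"aggkvist and Thomassen found such a cycle when $G$ is $(k+1)$-connected, and Kawarabayashi showed that, under the conjectured hypotheses, one or two disjoint cycles cover $L$. We prove the conjecture for every $k$.
\end{abstract}

\section{Introduction}
We consider finite graphs without loops or multiple edges. A theorem of Dirac \cite{Dirac} says that any $k\ge 2$ vertices of a $k$-connected graph lie on a common cycle. For a set $L$ of $k$ independent edges there are two obvious obstacles. No cycle contains an edge cut of odd size. Also, the join of $K_{k-1}$ with $k$ disjoint edges is $(k-1)$-connected and has no cycle through those $k$ edges. Lov\'asz \cite{Lov} and Woodall \cite{Woo} conjectured that nothing else can go wrong.

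\begin{conj}[Lov\'asz, Woodall]\label{conj}
Let $L$ be a set of $k$ independent edges in a $k$-connected graph $G$. If $k$ is even or $G-L$ is connected, then $G$ has a cycle containing $L$.
\end{conj}

The case $k=3$ is due to Lov\'asz, the case $k=4$ to Erd\H{o}s and Gy\H{o}ri \cite{EG} and to Lomonosov \cite{Lom}, and the case $k=5$ to Sanders \cite{San}. For general $k$, Woodall \cite{Woo} used his Hopping Lemma to show that connectivity $2k-2$ suffices. Thomassen \cite{Tho} lowered this to about $3k/2$, and H\"aggkvist and Thomassen came within one of the conjecture.

\begin{thm}[H\"aggkvist and Thomassen, \cite{HT}]\label{thm:HT}
Any $k$ independent edges of a $(k+1)$-connected graph lie on a common cycle.
\end{thm}

With the conjectured connectivity, the following is known.

\begin{thm}[Kawarabayashi, \cite{Kaw}]\label{thm:K}
Under the hypotheses of Conjecture~\ref{conj}, the set $L$ is contained in one cycle or in the union of two disjoint cycles.
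\end{thm}

Kawarabayashi presented Theorem~\ref{thm:K} as the first step of a proof of the conjecture, and outlined the remaining steps. To our knowledge these have not appeared, and Knappe and Pitz \cite{KP}, who solved the analogous problem for closed trails, still state it as a conjecture.

Our use of fans resembles the way Stephens and Ye \cite{SY} removed the last unit of connectivity in the kite-linkage problem. They fix a skeleton of paths, enlarge a fan into it by Perfect's Theorem \cite{Per} without giving up its old ends, and reroute according to where the fan lands. Here the skeleton is a cycle through part of $L$. We need several fans at once, and they may cross each other. Lemma~\ref{lem:pocket} removes this difficulty by allowing the paths of a fan to be replaced with single edges. Perfect's Theorem extends the lemma to fans that start from both ends of an edge of $L$, and these fans supply the one additional path that we need.

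Lemma~\ref{lem:pocket} takes the place of the Hopping Lemma. Its proof combines the lollipop exchange of Thomason \cite{Thomason}, cancellation in characteristic two as in \cite{BHT,Wah}, and the linear representation of linkages going back to Mason \cite{Mas}. The deletion-or-contraction step in Claim~1 is in the spirit of Hind and Oellermann \cite{HO}, and Claim~5 uses the exchange of Chv\'atal and Erd\H{o}s \cite{CE}. Our main result is as follows.

\begin{thm}\label{thm:main}
Conjecture~\ref{conj} holds for every positive integer $k$.
\end{thm}

Theorem~\ref{thm:main} contains Theorems~\ref{thm:HT} and~\ref{thm:K}, and the two examples above show that it is best possible.

\section{Proof of Theorem~\ref{thm:main}}
We shall prove a stronger statement, Theorem~\ref{thm:rich}, whose hypotheses survive our reductions. We first collect the tools.

For a vertex set $X$, let $N(X)$ be the set of vertices outside $X$ with a neighbor in $X$. A path may consist of one vertex. A set $B$ is {\em linked to} a set $Z$ if there are $|B|$ disjoint paths from $B$ to $Z$. We always stop such paths at their first vertex in $Z$. We use Perfect's Theorem in the following form.

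\begin{thm}[Perfect, \cite{Per}]\label{thm:P}
If $B$ and $B'$ are linked to $Z$ and $|B|<|B'|$, then $B\cup\{s\}$ is linked to $Z$ for some $s\in B'\setminus B$.
\end{thm}

Let $L$ be a set of $k\ge 3$ independent edges of a graph $G$. An {\em $L$-cycle} is a cycle containing $L$. The vertices of $T=V(L)$ are the {\em terminals}. The {\em mate} of a terminal $a$ is the terminal $\bar a$ with $a\bar a\in L$. A {\em $T$-path} joins two terminals and contains no other terminal.

\medskip
\noindent{\bf Definition.} Let $e\in L$. A {\em source} on $e$ is a nonempty set $U\subseteq V(e)$. Put $N_U=N(U)\setminus V(e)$. We write $a$ for the source $\{a\}$.

(1) A {\em fan} from $U$ is a family of disjoint paths in $G-V(e)$ from $N_U$ to $T\setminus V(e)$, each meeting $T$ only in its last vertex. Let $\rho(U)=\rho_G(U)$ be the largest size of a fan from $U$. The source is {\em rich} if $\rho(U)\ge k-2+|U|$.

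(2) Let $A$ be a set of non-terminals and let $Z=N(U\cup A)\setminus V(e)$. We call $A$ a {\em pocket} of $U$ with {\em boundary} $Z$ if some $|Z|$ vertices of $N_U$ are linked to $Z$ in $G[A\cup Z]$. When $|U|=2$, we also require that, for each $t\in U$, at least $|Z|-1$ vertices of $N_t$ are linked to $Z$ in $G[A\cup Z]$.

(3) If $k$ is odd, an {\em odd obstruction} is a partition $(T_1,T_2)$ of $T$ such that every edge of $L$ joins $T_1$ to $T_2$ and every $T$-path from $T_1$ to $T_2$ joins two mates. If $k$ is even, there is no odd obstruction.

\begin{thm}\label{thm:rich}
If $k\ge3$, every source is rich and there is no odd obstruction, then $G$ has an $L$-cycle.
\end{thm}

The next lemma says that a source may be joined to the boundary of its pocket at no cost.

\begin{lem}\label{lem:pocket}
Let $U$ be a source on $e$, let $A$ be a pocket of $U$ with boundary $Z$, and let $G^+$ arise from $G$ by adding edges between $U$ and $Z$. Let $D\subseteq V(G)\setminus A$. Let $F\subseteq E(G)$ be such that $e\in F$, $|F|\ge 2$, and no edge of $F-e$ has an end in $A\cup V(e)$. If $G^+-D$ has a cycle containing $F$, then so does $G-D$.
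\end{lem}

\begin{proof}
The linkage conditions on $A$ still hold in $G-D$ with boundary $Z\setminus D$, and the edges of $L\setminus F$ play no role. So assume $D=\emptyset$. Let $e=a\bar a$ and $H=G-V(e)$. Take an indeterminate $\xi_z$ for each vertex $z$ of $H$ and $\xi_f$ for each edge $f$ of $H$, and work in the field that they generate over $\mathbb F_2$. For $u,v\in V(H)$ put
\[
w(u,v)=\sum_{(P,M)}\ \prod_{f\in E(P)}\xi_f\ \prod_{f\in M}\xi_f^2\prod_{z\notin V(P)\cup V(M)}\xi_z ,
\]
where $P$ runs over the $(u,v)$-paths of $H$ containing $F-e$, and $M$ runs over the matchings of $H-V(P)$. Distinct pairs give distinct monomials. So $w(u,v)\ne0$ if and only if such a path exists. Also $w(u,v)=w(v,u)$ and $w(u,u)=0$.

We show that, for $u\in A$ and $v\in V(H)$,
\begin{equation}\label{eq:harm}
\xi_u\,w(u,v)+\sum_{u'\in N_H(u)}\xi_{uu'}\,w(u',v)=0.
\end{equation}
The terms on the left correspond to triples $(u',P,M)$ in which $u'\in N_H(u)\cup\{u\}$ is the first vertex of $P$. The set $F-e$ is nonempty and has no edge at $u$, so the triples can be paired as follows.
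\begin{itemize}
\item If $u\notin V(P)\cup V(M)$, pair the triple with $(u,uP,M)$. This uses all triples in which $u$ is the first vertex of the path.
\item If $uu''\in M$, pair the triple with $(u'',u''uP,M-uu'')$. This uses all triples in which $u$ is the second vertex of the path.
\item In each remaining triple, $u$ has a predecessor $u^-\ne u'$ on $P$. Pair the triple with $(u^-,P-u^-u+u'u,M)$.
\end{itemize}
Paired triples contribute the same monomial, which proves \eqref{eq:harm}.

Call $B\subseteq A\cup Z$ a {\em base} if $|B|=|Z|$ and $B$ is linked to $Z$ in $G[A\cup Z]$. Call $v\in V(H)$ {\em null} if $w(\cdot,v)$ vanishes on $A\cup Z$. If $w(\cdot,v)$ vanishes on a base $B$, then $v$ is null. Indeed, \eqref{eq:harm} is then a square homogeneous system for the values on $(A\cup Z)\setminus B$. In its matrix, substitute $1$ for the indeterminates of the edges on the linking paths and of the vertices off these paths, and $0$ for all others. The system becomes triangular along each path, with unit diagonal. Hence its determinant is a nonzero polynomial.

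Suppose that $G$ has no cycle containing $F$. Then $w$ vanishes on $N_a\times N_{\bar a}$. If $U=\{a\}$, then $N_a$ contains a base. So every vertex of $N_{\bar a}$ is null, and $G^+$ has no cycle containing $F$.

Let $U=\{a,\bar a\}$. We may assume $Z\neq\emptyset$. By Theorem~\ref{thm:P}, there are bases $B\cup\{s\}$ and $B'\cup\{s'\}$ with $B\subseteq N_a$, $B'\subseteq N_{\bar a}$ and $s,s'\in N_U$. If $s\notin N_a$, then $s\in N_{\bar a}$, so $w(\cdot,s)$ vanishes on $B\cup\{s\}$ and $s$ is null. Whether or not $s\in N_a$, we get $w(s,v)=0$ for all $v\in B'$. So every vertex of $B'$ is null. Then $w(\cdot,s')$ vanishes on $B'\cup\{s'\}$, so $s'$ is null. By the symmetry of $w$, every vertex of $A\cup Z$ is now null. Again $G^+$ has no cycle containing $F$.
\end{proof}

\begin{lem}\label{lem:edge}
Let $U$ be a source on $e$, and let $f$ be an edge with no end in $U$ such that $\rho_{G-f}(U)<\rho_G(U)$. If $|U|=2$, assume $\rho_G(t)\ge\rho_G(U)-1$ for each $t\in U$. Then $f=pq$, where $p$ lies in a pocket $A$ of $U$ and $q$ lies in its boundary, and $\rho_{G-f+tq}(U)\ge\rho_G(U)$ for each $t\in U$. Moreover, every component of $G[A]$ meets $N_U$.
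\end{lem}

\begin{proof}
By Menger's Theorem, a set $Z_0$ of $\rho_G(U)-1$ vertices separates $N_U$ from $T\setminus V(e)$ in $G-V(e)-f$. Let $A$ be the set of vertices reachable from $N_U\setminus Z_0$ in $G-V(e)-f-Z_0$. It contains no terminal. Some path of a largest fan from $U$ in $G$ avoids $Z_0$. It must leave $A$ along $f$, say from $p$ to $q$. Every path of a fan from $U$, or from a vertex of $U$, stays in $A$ until it meets $Z_0\cup\{q\}$. These initial parts show that $A$ is a pocket with boundary $Z_0\cup\{q\}$. In $G-f+tq$, the path through $f$ can be replaced by its part starting at $q$.
\end{proof}

We apply the two lemmas through the following procedure.

\medskip
\noindent{\bf Reduction.} Suppose that no two non-terminals of $G$ are adjacent. Let $K$ be a subgraph containing $L$, let $\mathcal U$ be a family of sources, and let $\Sigma$ be their union. If $\mathcal U$ contains a source of size two, we require that it and both of its one-vertex subsets are rich members of $\mathcal U$.

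Delete, one at a time, the edges $f\notin E(K)$ with no end in $\Sigma$. Before deleting $f$, consider in turn each $U\in\mathcal U$ for which $\rho(U)$ would decrease (for $|U|=2$, would fall below $k$). Take the pocket $A$ given by Lemma~\ref{lem:edge}, and join every vertex of $U$ to every boundary vertex outside $\Sigma$. We say that $A$ is {\em used}. Note that $A\subseteq N_U$, so the new edges join two terminals if $|U|=1$. The final graph $G^*$ contains $K$ and has the following properties.

\begin{itemize}
\item[(R1)] Every edge of $G^*$ outside $K$ has an end in $\Sigma$. For $U\in\mathcal U$, we have $\rho_{G^*}(U)\ge\rho_G(U)$ if $|U|=1$, and $\rho_{G^*}(U)\ge k$ if $|U|=2$.
\item[(R2)] If $z$ lies in a used pocket of $U$, then $z$, and every neighbor of $z$ in $K$ outside $\Sigma$, has a neighbor in $U$ in $G^*$.
\item[(R3)] Let $F\subseteq E(K)$ and $D\subseteq V(G)$. Suppose that, for every used pocket $A$ of a source $U$, either $U\subseteq D$ or $F$ and $D$ satisfy the hypotheses of Lemma~\ref{lem:pocket}. If $G^*-D$ has a cycle containing $F$, then so does $G-D$.
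\end{itemize}
Property (R3) follows by undoing the steps in reverse order. In particular, a reduction never creates an $L$-cycle.

\medskip
\noindent{\bf Proof of Theorem~\ref{thm:rich}.} Choose a counterexample $G$ for which $G-T$ has as few edges as possible. Adding edges preserves the hypotheses. So we may assume that $G$ is {\em saturated}: adding any missing edge with an end in $T$ creates an $L$-cycle. By Lemma~\ref{lem:pocket}, each vertex of a source is then adjacent to the whole boundary of every pocket of that source.

\claim{1}{No two non-terminals are adjacent.}
Suppose $f=pq$ joins two non-terminals. By Lemma~\ref{lem:edge} and saturation, every source is rich in $G-f$. By the choice of $G$, the graph $G-f$ has an odd obstruction $(T_1,T_2)$. For each component of $G-f-T$, its neighbors in $T$ lie in $T_1$, or lie in $T_2$, or are two mates.

In $G-f$, a fan from $a\in T_i$ ends in $T_i$ and uses only components whose neighbors lie in $T_i$. It cannot contain both $p$ and $q$, since $(T_1,T_2)$ would then be an odd obstruction in $G$. So it survives the contraction of $f$. The fans from $a$ and $\bar a$ are disjoint, so $\rho_{G/f}(\{a,\bar a\})\ge 2k-3\ge k$. Thus every source is rich in $G/f$. The same pairs of terminals are joined by $T$-paths in $G/f$ as in $G$, and $G/f$ has no $L$-cycle. This contradicts the choice of $G$, and proves Claim~1.

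\medskip
For a terminal $a$ and a set $W\subseteq N_a\setminus T$, put $N^a(W)=N(W)\setminus(N(a)\cup\{a\})$. Let $\Gamma_a$ consist of the terminals in $N_a$ and the non-terminals $z\in N_a$ with $N^a(\{z\})\ne\emptyset$. By Claim~1, every path of a fan from $a$ meets $\Gamma_a$. Hence
\begin{equation}\label{eq:gamma}
|\Gamma_a|\ge k-1\qquad\text{and}\qquad|\Gamma_a\cup\Gamma_{\bar a}|\ge k .
\end{equation}

\claim{2}{If $\emptyset\ne W\subseteq\Gamma_a\setminus T$, then $|N^a(W)|>|W|$.}
Let $W$ be a minimal set for which this fails. Then $|N^a(W)|=|W|$, and Hall's Theorem matches $W$ onto $N^a(W)$. So $W$ is a pocket of $a$ whose boundary contains $N^a(W)$. This contradicts saturation, and proves Claim~2.

\medskip
A {\em split} $(C,Q)$ consists of a cycle $C$ and a path $Q$ which are disjoint and together contain $L$, where the first and last edges of $Q$ are in $L$. Its {\em size} is $|L\cap E(Q)|$. We regard an $L$-cycle as a split of size $0$. Let $j\ge1$ be the least size of a split, with $j=k-1$ if there is no split of size less than $k$. Put $n=k-j$. Our first goal is $j=1$.

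Consider the cycle of a split, or a path which contains $L$ and begins and ends with edges of $L$, and orient it. Its {\em segments} are the $T$-paths on it other than the edges of $L$. We number them $S_1,S_2,\ldots$ in order, cyclically for a cycle. The segment $S_i$ runs from $l_i$ to $r_i$, so that $r_il_{i+1}\in L$. By Claim~1, a segment has at most one further vertex, its {\em middle vertex}. An {\em ear} of the cycle $C$ of a split is a path which contains $L\setminus E(C)$ and meets $C$ exactly in its two ends.

\claim{3}{Suppose $j\ge2$. Then $n\ge j$. If the cycle of some split has an ear joining two vertices $l_s$ and $l_i$, then $n\ge 2j-2$.}
Since $T$ is not a clique, saturation gives a path $P$ which contains $L$ and joins two terminals $p$ and $q$.

For the second assertion we choose $P$ differently. Start at $p=r_s$, follow the cycle forward to $l_i$, follow the ear to $l_s$, and follow the cycle backward to $q=r_i$. If $S_s$ has a middle vertex, it is not adjacent to $q$, as there is no $L$-cycle. Contract it into $p$. Likewise contract the middle vertex of $S_i$, if any, into $q$. This lowers neither $\rho(p)$ nor $\rho(q)$, and creates no split of size less than $j$. Now $pl_s$ and $ql_i$ are edges.

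In both cases reduce with $K=P$ and the sources $p$ and $q$. From now on $S_1,\ldots,S_{k-1}$ are the segments of $P$, numbered from $p$. For $t\in\{p,q\}$, let $I_t$ and $J_t$ be the sets of indices $m$ such that, in $G^*$, the vertex $t$ has a neighbor in $S_m-r_m$ and in $S_m-l_m$, respectively.

Take a fan of size $k-1$ from $p$ in $G^*$. The first vertices of its paths, together with $\bar p$, are $k$ distinct neighbors of $p$. They lie on segments, since otherwise (R1) gives a path that closes $P$ to an $L$-cycle. If three of them lie on $S_m=l_mzr_m$, then the fan path from $z$ ends at $q$. In that case $P-zr_m+zq+pr_m$ is an $L$-cycle. So each segment contains at most two of them, and $|I_p|+|J_p|\ge k$. Similarly $|I_q|+|J_q|\ge k$.

Let $m=\max I_p$, and suppose $m>n$. Then $G^*$ has a cycle through the first $m$ edges of $L$ on $P$ which avoids $D=V(P[r_m,q])$. By (R2), no used pocket of $p$ meets $D$. So (R3) gives a split of size $k-m<j$, which is impossible. Hence $|I_p|\le n$, and by symmetry $|J_q|\le n$. Therefore
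\begin{equation}\label{eq:path}
|I_q|+|J_p|\ge 2k-2n=2j.
\end{equation}

A {\em crossing} is a pair $m<m'$ with $m\in I_q$ and $m'\in J_p$. Suppose one exists, and choose it with $m'-m$ least. No index strictly between $m$ and $m'$ is in $I_q\cup J_p$. So no used pocket meets $D=V(P[r_m,l_{m'}])$. The two edges defining the crossing give a cycle in $G^*-D$ through all edges of $L$ outside $D$. By (R3), $m'-m\ge j\ge 2$.

Thus, with or without a crossing, $I_q+1$ and $J_p$ are disjoint subsets of $\{1,\ldots,k\}$. By \eqref{eq:path}, $2j\le k$, that is, $n\ge j$. Under the second hypothesis, the two edges obtained above form a crossing. Then $I_q+1$ and $J_p$ both miss $m+2,\ldots,m'-1$. So $2j\le k-(j-2)$, which finishes the proof of Claim~3.

\claim{4}{Suppose $j\ge2$. There are a split $(C,Q)$ of size $j$, an orientation of $C$, and sets $X,Y\subseteq\mathbb Z_n$ with $|X|\ge n-j+2$ and $|Y|\ge n-j+1$, such that $C$ has an ear from $l_s$ to $l_i$ whenever $s\in X$, $i\in Y$ and $s\ne i$.}
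By Claim~3 we have $n\ge j\ge2$, so a split $(C,Q)$ of size $j$ exists. Let $a$ and $b$ be the ends of $Q$. Let $v$ be the first terminal after $\bar a$ on $Q$, and put $Q_0=Q[\bar a,v]-\bar a$. Reduce with $K=C\cup Q$ and the sources $a$, $\bar a$, $\{a,\bar a\}$ and $b$. For each of these sources $U$, let
\[
c(U)=\sum_{i\in\mathbb Z_n}\min\{2,\,|N_{G^*}(U)\cap V(S_i)|\}.
\]
At most $2j-2$ paths of a fan from $U$ end on $Q$. By (R1), each of the others lies in a segment of $C$. So $c(U)\ge n-j+|U|$.

If $a$ has a neighbor on $Q_0$ in $G^*$, put $U=\{a,\bar a\}$. Then $G^*[V(Q)]$ has a path through $L\cap E(Q)$ from $\bar a$ to $b$, as well as one from $a$ to $b$. Otherwise put $U=\{a\}$. Then no fan path from $a$ ends at $v$, so $c(a)\ge n-j+2$. In this second case no pocket of $\{a,\bar a\}$ was used, because its boundary would meet $Q_0$. We then discard all edges added at $\bar a$. They join $\bar a$ to terminals other than $a$ and $b$, so they play no part in the fans and pockets of $a$ and $b$. Hence (R3) holds with only the pockets of $a$ and $b$ counted as used.

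In both cases $c(U)\ge n-j+2$ and $c(b)\ge n-j+1$. Moreover, any two distinct vertices $x\in N_{G^*}(U)$ and $y\in N_{G^*}(b)$ of $C$ are joined by an ear in $G^*$. We claim the following.

\begin{itemize}
\item[$(*)$] Let $P$ be a subpath of $C$ between such vertices $x$ and $y$, with its first and last edges not in $L$. Then $P$ has at least $j$ edges of $L$.
\end{itemize}
Take a shortest counterexample $P$. It has an edge of $L$, as there is no $L$-cycle. Let $Q'$ be its shortest subpath containing $L\cap E(P)$. If a middle vertex of $Q'$ lay in a used pocket, then (R2) would put both ends of its segment in $N_{G^*}(U)$, or both in $N_{G^*}(b)$. This would give a shorter counterexample. So we may replace $P$ by the ear and apply (R3) with $D=V(Q')$. We get a split of size less than $j$, a contradiction. This proves $(*)$.

By $(*)$, if both $U$ and $b$ have neighbors on a segment, then they have just one, and it is the same vertex. We now label the segments. If $U$ or $b$ has at least two neighbors on $S_i$, give $S_i$ both labels $l$ and $r$. If $S_i$ has exactly one neighbor $z$ of $U\cup\{b\}$, give it one label. This is $l$ if $z=l_i$, it is $r$ if $z=r_i$, and it may be either if $z$ is the middle vertex. Let $X_l$ and $X_r$ be the sets of indices of the segments that have a neighbor of $U$ and carry the respective label. Define $Y_l$ and $Y_r$ in the same way for $b$. Then $|X_l|+|X_r|=c(U)\ge2$ and $|Y_l|+|Y_r|=c(b)\ge1$.

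The sets $X_l$ and $Y_r$ are disjoint. If both are nonempty, apply $(*)$ to a shortest forward interval from $X_l$ to $Y_r$. It gives $|X_l|+|Y_r|\le n-j+1$. Then $X_r$ and $Y_l$ are nonempty too, and likewise $|X_r|+|Y_l|\le n-j+1$. This contradicts $c(U)+c(b)\ge 2(n-j+1)+1$. So one of $X_l,Y_r$ is empty, and by symmetry so is one of $X_r,Y_l$.

It follows that only one label occurs, however the free choices were made. In particular no segment has both labels, and at least two segments are labelled. So there was no free choice. After reversing $C$ if necessary, all neighbors of $U\cup\{b\}$ on $C$ are vertices $l_i$. Put $X=X_l$ and $Y=Y_l$. By (R2), no used pocket meets $C$.

Let $s\in X$ and $i\in Y$ be distinct, and let $P$ be a subpath of $C$ between $l_s$ and $l_i$. Apply (R3) with $F=E(P)\cup(L\cap E(Q))$ and $D=V(C)\setminus V(P)$. This turns the ear in $G^*$ into an ear in $G$, and proves Claim~4.

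\claim{5}{$j=1$.}
Suppose $j\ge2$, and take $C$, $X$ and $Y$ from Claim~4. By Claim~3, $n\ge2j-2$, so $|X|+|Y|>n$. Choose $i\in Y$ with $i+1\in X$. At most $j-2$ indices lie outside $X$, so there is $s\in X$ with $1\le i-s\le j-1$. Let $E$ be an ear from $l_s$ to $l_i$. Traversing $E$ from $l_s$, let $u_m$ be the second end of its $m$-th edge in $L$. Let $R$ be the subpath of $C$ that runs forward from $r_i$ to $l_i$.

Take a fan of size $k-1$ from $r_i$, and stop each path at its first vertex in $R\cup E$. The last vertices are distinct, and none is the mate $l_{i+1}$ of $r_i$. There are only $(n-1)+(j-1)=k-2$ vertices among the $l_t$ with $t\ne i+1$ and $u_1,\ldots,u_{j-1}$. So there is a path $P$, internally disjoint from $R\cup E$, from $r_i$ to another vertex $p$ of $R\cup E$ which is neither one of the $l_t$ nor one of $u_1,\ldots,u_{j-1}$.

First let $p$ be an internal vertex of $E$. If $E[p,l_i]$ has an edge of $L$, then the cycle $R\cup P\cup E[p,l_i]$ gives a split of size less than $j$, whose path (if any) is contained in $E[l_s,p]-\{l_s,p\}$. Otherwise the cycle $R[r_i,l_s]\cup E[l_s,p]\cup P$ and the path $R[r_s,l_i]$ form a split of size $i-s<j$. Both are impossible.

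So $p\in S_t-l_t$ with $i<t<i+n$. Let $s'\in X$ be largest with $i<s'\le t$. Then $t-s'<j$. Let $E'$ be an ear from $l_{s'}$ to $l_i$. If $P$ is disjoint from $E'$, then the cycle
\[
R[r_i,l_{s'}]\cup E'\cup R[p,l_i]\cup P
\]
gives a split of size $t-s'$, with path $R[r_{s'},l_t]$ when $s'<t$. Hence $P=r_izp$ for a non-terminal $z$ of $E'$. If $E'[z,l_i]$ has an edge of $L$, then $R\cup r_iz\cup E'[z,l_i]$ gives a split of size less than $j$, as before. Otherwise $E'[l_{s'},z]\cup zp$ is an ear, and substituting it for $R[l_{s'},p]$ in $C$ gives a split of size $t-s'$. These contradictions prove Claim~5.

\medskip
Call $(e,C)$ a {\em pair} if $e=ab\in L$ and $C$ is a cycle of $G-\{a,b\}$ containing $L-e$. Pairs exist by Claim~5, and $C$ has $k-1$ segments. If $a$ and $b$ are joined to distinct vertices of one segment by disjoint paths with no other vertex on $C$, then $e$ can be {\em inserted} there to give an $L$-cycle. So this never happens.

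A segment is an {\em $a$-segment} if it has exactly two vertices of $\Gamma_a$ and no neighbor of $b$. A {\em $b$-segment} is defined symmetrically. A segment is {\em shared} if it has exactly one neighbor of $\{a,b\}$, and this {\em shared vertex} is in $\Gamma_a\cap\Gamma_b$. The pair is {\em normal} if $\Gamma_a\cup\Gamma_b\subseteq V(C)$ and every segment has one of these three types. In a normal pair $|\Gamma_a|+|\Gamma_b|=2k-2$. So by \eqref{eq:gamma}, the numbers of $a$-segments and of $b$-segments are equal and positive.

\claim{6}{Let $(ab,C)$ be a pair.

{\rm(1)} Every vertex in exactly one of $\Gamma_a$ and $\Gamma_b$ lies on $C$. No segment has three vertices of $\Gamma_a$ or three vertices of $\Gamma_b$.

{\rm(2)} The pair can be made normal by repeating the following step. Replace a segment $S_i$ that has no neighbor of $\{a,b\}$ by a path $l_ivr_i$, where $v\in\Gamma_a\cap\Gamma_b$ is not on the cycle.}
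Suppose (1) fails. By symmetry, there is a non-terminal $z\in\Gamma_a$ such that either $z\notin V(C)\cup\Gamma_b$, or $z$ is the middle vertex of a segment $lzr$ with $l,r\in\Gamma_a$.

In the second case $b$ has no neighbor on $lzr$. In that case delete, one at a time, the edges joining $l$ or $r$ to a non-terminal neighbor of $b$. None of them is on $C$. No deletion lowers $\rho(b)$. Otherwise Lemmas~\ref{lem:edge} and~\ref{lem:pocket} would let us add $bl$ or $br$ without creating an $L$-cycle, although $ab$ could then be inserted.

In both cases, now contract $z$ into $a$. In the second case also add the edge $lr$ if it is missing, and use it in $C$ in place of $lzr$. Call the resulting graph $G'$. Put $F=L$ in the first case and $F=L+lr$ in the second.

No cycle of $G'$ contains $F$. This is clear in the first case. In the second case, such a cycle must use a new edge $at$ with $t\in N_G(z)$, since otherwise we restore $lzr$. Say it visits $a,t,l,r$ in this order. Replacing $at$ and $lr$ by $al$ and $tzr$ gives an $L$-cycle of $G$.

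By Claim~2, Hall's condition for matching $\Gamma_a\setminus T$ into $N^a(\Gamma_a\setminus T)$ holds even when $z$ is counted twice. So $\rho_{G'}(a)\ge|\Gamma_a|+1\ge k$. Also $\rho_{G'}(b)\ge k-1$: in the first case this follows from Claim~2 as $z\notin\Gamma_b$, and in the second $z$ is not adjacent to $b$.

Reduce $G'$ with $K=C+ab$ and the sources $a$ and $b$. By (R1), the $2k-1$ paths of the two fans now lie in the $k-1$ segments. Some segment contains three of them, so $a$ and $b$ have distinct neighbors on it. In the second case this segment is not $lr$, since the reduction never joins $b$ to $l$ or $r$. Inserting $ab$ gives a cycle containing $F$, contrary to (R3). This proves (1).

By (1), $\Gamma_a\setminus V(C)=\Gamma_b\setminus V(C)$. Call this set $W$. Suppose some $v\in W$ is adjacent to both ends of a segment. Then that segment has no neighbor of $\{a,b\}$, since $ab$ cannot be inserted. So the step in (2) applies, and it makes $W$ smaller. Repeat until there is no such $v$.

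For $t\in\{a,b\}$ let $\Lambda_t=(\Gamma_t\cup N(W))\cap V(C)$. If a vertex of a segment lies in $N(W)$, then no other vertex of that segment lies in $\Lambda_a\cup\Lambda_b$, since $ab$ cannot be inserted. Together with (1), this shows that each segment contributes at most $2$ to $|\Lambda_a|+|\Lambda_b|$. If $W\ne\emptyset$, then Claim~2 and \eqref{eq:gamma} give $|\Lambda_a|,|\Lambda_b|\ge k$, a contradiction. So $W=\emptyset$, and by \eqref{eq:gamma} every segment contributes exactly $2$. The pair is normal, and Claim~6 is proved.

\medskip
Let $(e,C)$ be a normal pair with $e=ab$. Suppose that $S_i-r_i$ meets $\Gamma_a$ and $S_{i+1}-l_{i+1}$ meets $\Gamma_b$. Let $x$ be the last vertex of $\Gamma_a$ on $S_i-r_i$, and let $y$ be the first vertex of $\Gamma_b$ on $S_{i+1}-l_{i+1}$. Let $R$ be the subpath of $C$ running forward from $y$ to $x$. Put
\[
a'=r_i,\qquad b'=l_{i+1},\qquad e'=a'b',\qquad C'=R\cup xaby .
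\]
We say that the pair $(e',C')$ is obtained by {\em swapping at $i$}. Its segments are $S_i'=S_i[l_i,x]\cup xa$, $S'_{i+1}=by\cup S_{i+1}[y,r_{i+1}]$, and the {\em inner} segments $S_t$ with $t\ne i,i+1$.

\claim{7}{Both $a'x$ and $b'y$ are edges, and $(e',C')$ is normal.}
Suppose $a'x$ is not an edge. Then $S_i=xza'$ with $z\in\Gamma_{a'}\setminus\Gamma_a$, and $S_i'=xa$. As $z\notin V(C')$, Claim~6(1) gives $z\in\Gamma_{b'}$. Neither $a'$ nor $b'$ is adjacent to $a$, since $e'$ cannot be inserted in $xa$. As $z\notin\Gamma_a$, it follows that $z$ is not adjacent to $a$. The segment $xa$ has none of the three types for $e'$. So by Claim~6(2), some $v\in\Gamma_{b'}\setminus V(C')$ is adjacent to $a$. Then $v\ne z$, and the path $xza'b'va$ inserts $e'$, a contradiction. Hence $a'x$ is an edge, and by symmetry so is $b'y$.

If $(e',C')$ is not normal, Claim~6(2) now gives an inner segment $S_t$ and a vertex $v\notin V(C')$ adjacent to $a',b',l_t$ and $r_t$. Since $(e,C)$ is normal, there is a vertex $p\in\Gamma_a$ on $S_t-l_t$ or a vertex $p\in\Gamma_b$ on $S_t-r_t$. Accordingly, one of
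\[
R[y,l_t]\cup l_tvb'a'x\cup R[p,x]\cup paby,\qquad
R[y,p]\cup pbax\cup R[r_t,x]\cup r_tva'b'y
\]
is an $L$-cycle. This proves Claim~7.

\medskip
By Claim~7, $S_i'$ is an $a'$-segment or has shared vertex $x$. Likewise $S'_{i+1}$ is a $b'$-segment or has shared vertex $y$.

Let $s$ be an end of one of $e,e'$, and let $t$ be an end of the other. We say that $(s,t)$ is {\em excluded} if on no inner segment does a neighbor $p$ of $s$ strictly precede a neighbor $q$ of $t$. If $\bar sx$ and $\bar ty$ are edges, then $(s,t)$ is excluded, since otherwise
\[
R[y,p]\cup ps\bar sx\cup R[q,x]\cup qt\bar ty
\]
is an $L$-cycle. In particular, $(b,a')$ and $(b',a)$ are always excluded. If both $(s,t)$ and $(t,s)$ are excluded, then an inner $s$-segment has no neighbor of $t$, so it is a $\bar t$-segment. In the same way every inner $t$-segment is then an $\bar s$-segment.

\claim{8}{No normal pair has a shared segment.}
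Let $(ab,C)$ be normal. Suppose that $S_i$ has shared vertex $x\ne r_i$, and that $l_{i+1}$ is not a shared vertex. Name $a$ and $b$ so that $S_{i+1}$ is not an $a$-segment, and swap at $i$. Let $\alpha$ be the number of $a$-segments of $C$, and $\alpha'$ the number of $a'$-segments of $C'$. All $a$-segments are inner. As $bx$ is an edge, $(a,a')$ is excluded.

Suppose $S'_{i+1}$ is shared. Then $(a,b')$ is excluded. So every $a$-segment is an $a'$-segment, and every $b'$-segment is a $b$-segment. Hence $\alpha'=\alpha$ and $S_i'$ is shared. Now $(a',a)$ is excluded too, so every $a$-segment is a $b'$-segment. This is absurd, since $\alpha\ge1$. Thus $S'_{i+1}$ is a $b'$-segment.

Suppose $S_i'$ is shared. Then $(a',a)$ is excluded. So every $a$-segment is a $b'$-segment, and every $a'$-segment is a $b$-segment. Counting $S'_{i+1}$ as well, we get $\alpha+1\le\alpha'\le\alpha$. Thus $S_i'$ is an $a'$-segment. The vertex $a'$ is not adjacent to $a$, since otherwise $R\cup xbaa'b'y$ is an $L$-cycle. So $x$ is the middle vertex of $S_i$, and $l_ir_i$ is an edge.

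Not all segments are shared. So if some $l_i$ were a shared vertex, we could choose it so that $l_{i+1}$ is not, contrary to what we have just proved. By reversal, no $r_i$ is a shared vertex either. Consequently, in every normal pair, each shared vertex is the middle vertex of a segment whose ends are adjacent.

Now choose a shared segment $S_i$ such that $S_{i+1}$ is not shared, and swap as above. Neither $S_i'$ nor $S'_{i+1}$ is shared. Let $lzr$ be an inner segment shared for $e$. Since $(b,a')$ and $(b',a)$ are excluded, $a'r$ and $b'l$ are not edges. So if $lzr$ is not shared for $e'$, then $z$ lies in exactly one of $\Gamma_{a'}$ and $\Gamma_{b'}$. Replacing $lzr$ by $lr$ in $C'$ then contradicts Claim~6(1). The same argument applies with $e$ and $e'$ interchanged.

Thus $C'$ has exactly one shared segment fewer than $C$. But these numbers are $k-1-2\alpha'$ and $k-1-2\alpha$, which have the same parity. This proves Claim~8.

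\medskip
By Claims~6 and~8, every pair is normal, $k$ is odd, and each pair has $(k-1)/2$ segments of either type. Call $i$ a {\em change} of the pair $(ab,C)$ if $S_i$ is an $a$-segment and $S_{i+1}$ is a $b$-segment.

\claim{9}{Let $i$ be a change. Then $r_i\in\Gamma_a$ and $l_{i+1}\in\Gamma_b$. After swapping at $i$, every inner $a$-segment is an $a'$-segment and every inner $b$-segment is a $b'$-segment.}
If $r_i\notin\Gamma_a$, then $S_i=l_ixr_i$ with $l_i,x\in\Gamma_a$. Replacing $l_ixa$ by $l_ia$ in $C'$ gives a pair, which is normal. So $x\notin\Gamma_{a'}$, and hence $l_ir_i$ is an edge. Replacing $S_i$ by $l_ir_i$ in $C$ now gives a pair that is not normal, a contradiction. Thus $r_i\in\Gamma_a$, and symmetrically $l_{i+1}\in\Gamma_b$.

Since $(b',a)$ and $(b,a')$ are excluded, an inner segment violating the second assertion has a middle vertex $z$ and is of one of two kinds:
\begin{itemize}
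\item[(I)] it meets $\Gamma_a$ in $\{l_t,z\}$ and $\Gamma_{b'}$ in $\{z,r_t\}$;
\item[(II)] it meets $\Gamma_{a'}$ in $\{l_t,z\}$ and $\Gamma_b$ in $\{z,r_t\}$.
\end{itemize}
The two kinds are equally numerous. Suppose that they occur. If $i$ is the only change of $(e,C)$, then the segments of kind (II) precede those of kind (I) on $R$. In that case $(e',C')$ has a change other than $i$. Interchanging the two pairs if necessary, we may assume that $(e,C)$ has a change $h\ne i$. Put $a''=r_h$, $b''=l_{h+1}$ and $e''=a''b''$, and let $S_t$ be of kind (I).

By the first assertion, $S_h$ and $S_{h+1}$ are of neither kind. The same holds for $S_i$ and $S_{i+1}$ with respect to the swap at $h$. Hence each of $a,a',a''$ has a neighbor on $S_i-a'$ and one on $S_h-a''$. Likewise each of $b,b',b''$ has a neighbor on $S_{i+1}-b'$ and one on $S_{h+1}-b''$.

Delete $V(e')$, $V(e'')$ and the middle vertex of $S_t$ from $C$. This leaves three directed paths $P_1,P_2,P_3$, in cyclic order, where $P_1$ ends at $l_t$ and $P_2$ starts at $r_t$. Join $l_t$ through $a,b$ to the first segment of $P_3$. Join the last segment of $P_3$ through $a',b'$ to $r_t$. Join the last segment of $P_2$ through $a'',b''$ to the first segment of $P_1$. This yields an $L$-cycle, and the contradiction proves Claim~9.

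\medskip
Fix a pair $(ab,C)$. Let $T_1$ consist of $a$ and the terminals of the $a$-segments, and let $T_2=T\setminus T_1$. Then $|T_1|=|T_2|=k$. Suppose every $T$-path from $T_1$ to $T_2$ joins two mates. Then a fan of size $k-1$ from any terminal ends at all the other terminals of its class, so its mate lies in the other class. This makes $(T_1,T_2)$ an odd obstruction. Hence some $T$-path joins $t_1\in T_1$ to $t_2\in T_2$ with $t_2\ne\bar t_1$.

If $t_1=a$, this path has an internal vertex, which is in $\Gamma_a$ and so lies on an $a$-segment. The case $t_2=b$ is symmetric. In all cases, the path or one of its edges is a path $P$ from a vertex $u$ of an $a$-segment $S_s$ to a vertex $v$ of a $b$-segment $S_t$, with no other vertex in $V(C)\cup\{a,b\}$. The vertices $u$ and $v$ are not mates, and at least one of them is a terminal.

Suppose a vertex $p\in\Gamma_a$ strictly precedes $u$ on $S_s$, and a vertex $q\in\Gamma_b$ strictly precedes $v$ on $S_t$. Replacing $S_s[p,u]$ and $S_t[q,v]$ by $pabq$ and $P$ then gives an $L$-cycle. The same applies in the reverse direction. So, after reversing $C$ if necessary, no vertex of $\Gamma_a$ follows $u$ on $S_s$, and no vertex of $\Gamma_b$ precedes $v$ on $S_t$.

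Choose a change $i$ on the forward interval from $s$ to $t-1$, and swap at $i$. By Claim~9, if $s=i$ then $u=a'$, and if $t=i+1$ then $v=b'$. These cannot both hold, as $u$ and $v$ are not mates. If only $s=i$ holds, then $P$ joins $a'$ to the $b'$-segment $S_t$, so $e'$ can be inserted in $C'$. The case in which only $t=i+1$ holds is symmetric.

So $S_s$ and $S_t$ are inner, and $S_t$ precedes $S_s$ on $R$. Put $R'=R[y,v]\cup P\cup R[u,x]$. If $v$ is a terminal, then $v=l_t$. By Claim~9, $b'$ has a neighbor $q$ after $v$ on $S_t$. Also $a$ has a neighbor $p$ before $u$ on $S_s$. Then
\[
R'\cup xa'b'q\cup R[q,p]\cup paby
\]
is an $L$-cycle. Otherwise $u$ is a terminal, so $u=r_s$. Now $a'$ has a neighbor $p$ before $u$ on $S_s$, and $b$ has a neighbor $q$ after $v$ on $S_t$. Then $R'\cup xabq\cup R[q,p]\cup pa'b'y$ is an $L$-cycle. This final contradiction proves Theorem~\ref{thm:rich}. \qed

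\medskip
\noindent{\bf Proof of Theorem~\ref{thm:main}.} The case $k=1$ is trivial, and any two edges of a $2$-connected graph lie on a cycle. Let $k\ge3$.

Suppose a source $U$ on $e$ is not rich. By Menger's Theorem, a set $Z$ of at most $k-3+|U|$ vertices separates $N_U$ from $T\setminus V(e)$ in $G-V(e)$. Since $2k-2>|Z|$, some terminal lies outside $Z\cup V(e)$. It is separated from $U$ in $G$ by $Z\cup(V(e)\setminus U)$, which has at most $k-1$ vertices. So every source is rich.

Suppose $(T_1,T_2)$ is an odd obstruction. Then $k$ is odd, so $G-L$ is connected and has a $T$-path from $T_1$ to $T_2$. This path joins two mates $a$ and $\bar a$, so it passes through a component of $G-T$. As $G$ is $3$-connected, that component has a third neighbor $c\in T$. Then $c$ is joined by $T$-paths to both $a$ and $\bar a$, one of which lies in the other class. This contradicts the definition of an odd obstruction.

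By Theorem~\ref{thm:rich}, $G$ has a cycle containing $L$. \qed

\end{document}
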